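\documentclass{amsart}
\usepackage{amssymb,amsmath}

\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\asi}{\operatorname{asi}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U}
\newcommand{\Sym}{\mathfrak S}

\begin{document}
\title{On the values of the asymptotic separation index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 03E15; Secondary 54F45, 55M30, 05D10}

\begin{abstract}
We construct a hyperfinite locally finite Borel graph $\G$ with
$$\asi(\G)=2.$$
This answers in the negative the question of Conley, Jackson, Marks, Seward and Tucker-Drob whether a finite asymptotic separation index is always at most one.
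\end{abstract}

\maketitle

\section{Introduction}

The \emph{asymptotic separation index} $\asi(\G)$ of a locally finite Borel graph $\G$ is the least $s$ such that for every $r$ the vertices of $\G$ have a Borel coloring in $s+1$ colors with finite $r$-components. Here an \emph{$r$-chain} is a sequence in which consecutive points are at distance at most $r$, and two points lie in the same \emph{$r$-component} if a monochromatic $r$-chain joins them. Conley, Jackson, Marks, Seward and Tucker-Drob~\cite{CJMST} introduced this invariant together with the Borel asymptotic dimension, in whose definition the $r$-components must have uniformly bounded diameters.

The value of the index enters many estimates in Borel combinatorics. For example, the Borel chromatic number satisfies
$$\chi_B(\G)\le(\asi(\G)+1)\chi(\G)-\asi(\G)$$
\cite[Theorem 8.1]{CJMST}, and the index appears as an exponent in a Borel Local Lemma of Bernshteyn and Weilacher~\cite{BW}. However, the only values found so far were $0$, $1$ and $\infty$. The following problem was raised in~\cite[Section 4]{CJMST} and repeated in \cite{BW}, \cite{SWY}, \cite{GHZ}.

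\begin{question}[Conley--Jackson--Marks--Seward--Tucker-Drob]\label{problem}
Is there a locally finite Borel graph with $1<\asi(\G)<\infty$?
\end{question}

No such graph exists among the graphs of finite Borel asymptotic dimension \cite[Theorem 4.8(a)]{CJMST}. Greb\'{\i}k and Higgins~\cite{GH} excluded the graphs generated by one acyclic function, and Gao, Hu and Zou~\cite{GHZ} excluded those generated by finitely many commuting countable-to-one functions. Moreover, a locally finite graph of finite index has index at most one on an invariant comeager set \cite[Theorem 4.8(b)]{CJMST} and on an invariant conull set~\cite{We}. So neither category nor measure alone can detect an example.

We solve Problem~\ref{problem} by constructing a hyperfinite locally finite Borel graph with
$$\asi(\G)=2.$$
In fact, every Borel $2$-coloring of $\G$ has an infinite $1$-component. The degrees of $\G$ are unbounded. We do not know whether there is an example of bounded degree, or one with finite index greater than $2$.

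The graph is the $1$-skeleton of a complex with simply connected components, built over an explicit metric space $X$. A $2$-coloring with finite components would give a height cocycle on $X$ which is unbounded along every chain that goes to infinity. We prove that there is no such cocycle (Theorem~\ref{cocycle}). The space $X$ is the product of a compact group and the space of increasing sequences of integers. The first factor calls for a category argument. The second calls for the Galvin--Prikry theorem~\cite{GP}, as does the shift graph of Kechris, Solecki and Todor\v{c}evi\'c~\cite{KST}. The difficulty is that homogeneous sets cannot be chosen in an invariant Borel way. We adjoin the necessary choices to the compact group one at a time, each in infinitely many interchangeable copies. Our main tool, Theorem~\ref{extension}, shows by a cup-length argument that this can be done so that open sets keep containing long paths.

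\section{Preliminaries}

Cohomology is taken with coefficients in $\Z/2$, and only for semialgebraic sets. These sets are triangulable and have compact semialgebraic deformation retracts~\cite{BCR}. A class and its pull-back under a projection are denoted by the same letter. The next fact is the classical Lusternik--Schnirelmann argument.

\begin{prop}\label{cup}
If classes $\omega_1,\omega_2\in H^*(P)$ vanish on semialgebraic subsets $A_1,A_2\subset P$ respectively, then $\omega_1\omega_2$ vanishes on $A_1\cup A_2$.
\end{prop}
\begin{proof}
By tautness~\cite[Chapter 6]{Sp}, $\omega_i$ vanishes on an open neighborhood $U_i$ of $A_i$. Hence $\omega_1\omega_2$ comes from $H^*(P,U_1\cup U_2)$.
\end{proof}

We use a variant of the sweepouts of min-max theory (see~\cite{Gu}).

\begin{definition}
A finite family $\F$ of semialgebraic subsets of a nonempty semialgebraic set $P$ \emph{$d$-sweeps} $P$ if there are a semialgebraic set $T$, a nonzero class $\tau\in H^e(T)$ with $e\le d$, and a map $T\to\F$, $t\mapsto F_t$, with semialgebraic fibers such that $\tau$ vanishes on
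$$\{(p,t)\in P\times T\mid p\notin F_t\}.$$
\end{definition}

Thus $\{P\}$ $0$-sweeps $P$, while $\{\emptyset\}$ does not $d$-sweep $P$ for any $d$.

\begin{prop}\label{nil}
Suppose that $\F$ $d$-sweeps $P$, that $Q\subset P$ is semialgebraic, and that $\omega_0,\dots,\omega_d\in H^*(Q)$ vanish on $F\cap Q$ for all $F\in\F$. Then $\omega_0\cdots\omega_d=0$.
\end{prop}
\begin{proof}
We may assume that $T$ is compact and is triangulated so that $F_t$ is constant on open simplices. Passing to the $d$-skeleton, we may assume that $\dim T\le d$. Let $E_i$ be the set of $(p,t)\in Q\times T$ such that $p\in F_t$ and $t$ lies in an open $i$-simplex. It is a topological sum of products of sets $F\cap Q$ with open simplices, so $\omega_i$ vanishes on it. The class $\tau$ vanishes on the complement of $\bigcup E_i$. By Proposition~\ref{cup}, $\omega_0\cdots\omega_d\tau=0$ on $Q\times T$. Now apply the K\"unneth formula.
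\end{proof}

Throughout the paper,
$$\Sigma=\prod_{m\ge0}\Z/(8m+8),\qquad L=\bigoplus_{m\ge0}\Z/(8m+8)\subset\Sigma .$$
We write $L=L_k\oplus L^k$, where the finite group $L_k$ is the sum over $m<k$ and $L^k$ is the sum over $m\ge k$. Two elements of $L$ are \emph{adjacent} if all coordinates of their difference belong to $\{0,\pm1\}$. Connectedness of subsets of $L$ refers to this relation.

\begin{definition}
A \emph{plot} is a map $\phi:P\to L$ from a nonempty semialgebraic set, with finite image and semialgebraic fibers, such that every $p\in P$ has a neighborhood on which all values of $\phi$ are adjacent to $\phi(p)$. It is a \emph{$k$-plot} if $\phi(P)\subset L^k$.
\end{definition}

A plot takes connected sets to connected sets. Every nonempty finite connected subset of $L$ is the image of a plot defined on the circle $S^1$. If $\phi:P\to L_l$ and $\psi:T\to L^l$ are plots, then so is
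$$\phi+\psi:P\times T\to L,\qquad (p,t)\mapsto\phi(p)+\psi(t).$$
When $L$ acts on a space, we write $\phi b$ for the finite set $\phi(P)b$, and $\phi U$ for $\phi(P)U$.

We call a continuous map \emph{dominant} if its image is dense and the preimages of dense open sets are dense. Under such a map, preimages of meager sets are meager, and images of nonempty open sets are somewhere dense. For the standard facts on Borel sets we refer to~\cite{Ke}.

\section{Flexible flows}

By a \emph{flow} we mean a nonempty zero-dimensional Polish space $B$ on which $L\times\Gamma$ acts by homeomorphisms, where $\Gamma$ is a countable group given as the union of subgroups $\Gamma_0\subset\Gamma_1\subset\cdots$.

An \emph{$(m,l)$-crossing} is a finite connected set $F\subset L^l$ that contains $0$ and projects onto the $m$-th summand of $L$. For an open set $G\subset B$ we define the open set
$$O_{m,l}(G)=\{b\in B\mid Fb\subset G\text{ for some $(m,l)$-crossing }F\}.$$

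\begin{definition}
A flow $B$ is \emph{flexible} if for every nonempty open $G\subset B$ and every $l$ there is $r$ such that $L_r\Gamma_rO_{m,l}(G)$ is dense in $B$ for all $m\ge r$.
\end{definition}

If $r$ has this property, then so does every larger number. The space $\Sigma$ with trivial $\Gamma$ is flexible. Indeed, let $G$ be a cylinder defined by the coordinates below some $r\ge l$. Then $L_rG=\Sigma$, and $G\subset O_{m,l}(G)$ for $m\ge r$. An invariant dense $G_\delta$ subset of a flexible flow is flexible.

In this section we fix a flexible flow $B$, a number $j$, and a zero-dimensional compact metric space $C$ on which $L\times\Gamma$ acts by homeomorphisms. We also fix an equivariant continuous map $b\mapsto Y_b$ from $B$ to the space of nonempty compact subsets of $C$ with the Hausdorff metric. Put
$$Z=\{(b,y_0,y_1,\dots)\in B\times C^{\N}\mid y_i\in Y_b\text{ for all }i\},$$
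with the projection $\pi:Z\to B$ and the fibers $Z_b=\pi^{-1}(b)$. The group $L\times\Gamma$ acts on $Z$ diagonally. The group $\Sym$ of finitely supported permutations of $\N$ acts by permuting the $y_i$. We regard $Z$ as a flow with
$$\Gamma'=\Gamma\times\Sym,\qquad \Gamma'_r=\Gamma_r\ \ (r\le j),\qquad \Gamma'_r=\Gamma_r\times\Sym\ \ (r>j).$$
Our goal is to find a flexible subflow of $Z$.

A subset of $Z$ is \emph{simple} if it is the trace on $Z$ of a finite union of products of clopen subsets of $B$ and $C^\N$. Simple sets form an invariant algebra and a base of the topology. Each of them depends on only finitely many $y_i$. Since $Y_b$ is continuous in $b$, their projections to $B$ are clopen. For a simple set $A$, a plot $\phi:P\to L$ and a set $W\subset Z$, consider the finite family
$$\F(A,\phi,W)=\big\{\{p\in P\mid \phi(p)z\in A\}\ \big|\ z\in W\big\}.$$
The family $\F(A,\phi,Z_b)$ is a locally constant function of $b$. When $\F(A,\phi,W)$ $d$-sweeps $P$, we just say that it $d$-sweeps. We then describe the sweepout by $T$, $\tau$, and a finite-valued map $t\mapsto z_t\in W$ with semialgebraic fibers.

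\begin{definition}
A simple set $A$ is \emph{$(k,d)$-abundant} over a nonempty open set $V\subset B$ if $\F(A,\phi,Z_b)$ $d$-sweeps whenever $\phi$ is a $k$-plot and $\phi b\subset V$. It is \emph{abundant} over $V$ if this holds for some $k$ and $d$. It is \emph{large} if $L_kA$ is abundant over some $V$ for some $k$, and \emph{small} otherwise.
\end{definition}

Abundance is preserved when we enlarge $A$, $k$, $d$ or shrink $V$. So for a large set $A$ we may assume that $L_kA$ is $(k,d)$-abundant, with $k$ as large as we wish. It follows that largeness is invariant under $L\times\Gamma'$.

The next proposition allows us to push a sweepout off a set that is not abundant.

\begin{prop}\label{avoid}
Let a simple set $D$ be not abundant over a nonempty open set $U$. For every $k$-plot $\phi$ and every $d$ there are a $k$-plot $\phi'$ and a point $b'$ with $\phi'b'\subset\phi U$ such that the following holds for all simple sets $A$: if $\F(A,\phi',Z_{b'})$ $d$-sweeps, then $\F(A,\phi,\pi^{-1}(U)\setminus D)$ $d$-sweeps.
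\end{prop}
\begin{proof}
Take $l\ge k$ such that $\phi$ has values in $L_l$. There are an $l$-plot $\chi:Q\to L$ and a point $b'$ such that $\chi b'\subset U$ and $\F(D,\chi,Z_{b'})$ does not $d$-sweep. Put $\phi'=\phi+\chi$. Let $(T,\tau,z_t)$ be a sweepout for $\F(A,\phi',Z_{b'})$ with $\deg\tau\le d$. By the choice of $\chi$, the class $\tau$ is nonzero on
$$T'=\{(q,t)\in Q\times T\mid \chi(q)z_t\notin D\}.$$
The points $\chi(q)z_t$, $(q,t)\in T'$, lie in $\pi^{-1}(U)\setminus D$ and form the required sweepout.
\end{proof}

\begin{prop}\label{ideal}
The union of two small sets is small.
\end{prop}
\begin{proof}
Let $A_1,A_2$ be small, and suppose that $A=L_k(A_1\cup A_2)$ is $(k,d)$-abundant over $V$. Since $A_1$ is small, by local constancy there are a $k$-plot $\phi$ and a nonempty open $U$ such that $\phi U\subset V$ and $\F(L_kA_1,\phi,\pi^{-1}(U))$ does not $d$-sweep. Let $\phi$ have values in $L_l$, $l\ge k$. The set $D=L_lA_2$ is not abundant over $U$. By Proposition~\ref{avoid}, $\F(A,\phi,\pi^{-1}(U)\setminus D)$ $d$-sweeps. But this family is contained in $\F(L_kA_1,\phi,\pi^{-1}(U))$, a contradiction.
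\end{proof}

Let $K\subset Z$ be the complement of the union of all small sets. It is closed and invariant.

\begin{prop}\label{kernel}
A simple set is large if and only if it meets $K$. The map $\pi:K\to B$ is dominant.
\end{prop}
\begin{proof}
A simple set that meets $K$ is large by definition. Conversely, let $L_kA$ be abundant over $V$. We show that $\pi(A\cap K)$ has interior points.

If $b\notin\pi(A\cap K)$, then by compactness and Proposition~\ref{ideal} the set $A\cap Z_b$ lies in a small set $A'$. The clopen set $\pi(A\setminus A')$ misses $b$. So $A\cap\pi^{-1}(U)$ is small for a clopen neighborhood $U$ of $b$. In particular, $\pi(A\cap K)$ is closed. If it is nowhere dense, we can shrink $V$ to a clopen set such that $A\cap\pi^{-1}(hV)$ is small for all $h\in L_k$. Then $A''=A\cap\pi^{-1}(L_kV)$ is small. This is impossible, since $L_kA''$ and $L_kA$ coincide over $V$.

It follows that preimages of dense open sets are dense in $K$. The image of $K$ is dense because $\pi^{-1}(U)$ is large for every nonempty clopen $U$.
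\end{proof}

\begin{prop}\label{dense}
If $D$ is abundant over $U$, then $K\cap\Sym D\cap\pi^{-1}(U)$ is dense in $K\cap\pi^{-1}(U)$.
\end{prop}
\begin{proof}
Let $A\subset\pi^{-1}(U)$ be a simple set that meets $K$. Choose $k,d,V$ so that $L_kA$ is $(k,d)$-abundant over $V$ and $D$ is $(k,d)$-abundant over $U$. Choose $\Sym$-translates $D_h$ of $D$, indexed by $h\in L_k$, so that $A$ and the sets $D_h$ depend on pairwise disjoint groups of the coordinates $y_i$. By Proposition~\ref{kernel} it suffices to show that $A'=\bigcup_h(A\cap D_h)$ is large.

Let $\phi:P\to L$ be a $k$-plot with $\phi b\subset V$. Take a sweepout $(T,\tau,z_t)$ for $\F(L_kA,\phi,Z_b)$ with $\deg\tau\le d$. For $h\in L_k$ put $P_h=\{p\mid (h+\phi(p))b\in U\}$. We apply the abundance of $D_h$ to the plot $\phi|_{P_h}$ and the point $hb$. This gives a set $T_h$, a nonzero class $\tau_h$ of degree at most $d$, and points $z^h_t\in Z_b$ such that $\tau_h$ vanishes on
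$$\{(p,t)\in P_h\times T_h\mid (h+\phi(p))z^h_t\notin D_h\}.$$
If $P_h$ is empty, we let $T_h$ be a point and $\tau_h=1$.

To a parameter $(t,(t_h))\in T\times\prod_hT_h$ we assign a point $z\in Z_b$ that agrees with $z_t$ in the coordinates of $A$ and with $z^h_{t_h}$ in the coordinates of $D_h$. If $(h+\phi(p))z\in A$, then $p\in P_h$. Hence, by Proposition~\ref{cup}, the nonzero class $\tau\prod_h\tau_h$ vanishes on the set where $\phi(p)z\notin L_kA'$. So $L_kA'$ is $(k,d+d|L_k|)$-abundant over $V$.
\end{proof}

\begin{prop}\label{copies}
Let $A$ be $(k,d)$-abundant over $V$. Let $\phi$ be a $k$-plot and $U$ a nonempty open set with $\phi U\subset V$. Then $\F(A,\phi,\Sym x)$ $d$-sweeps for some $x\in K\cap\pi^{-1}(U)$.
\end{prop}
\begin{proof}
Choose $x\in K\cap\pi^{-1}(U)$ for which $\F_0=\F(A,\phi,\Sym x)$ has the largest cardinality. Let $D$ be the simple set of all $z$ with $\{p\mid\phi(p)z\in A\}\notin\F_0$. For $x'$ close to $x$ the family $\F(A,\phi,\Sym x')$ contains $\F_0$, and it is strictly larger if $x'\in\Sym D$. By Proposition~\ref{dense}, $D$ is not abundant over $U$. By Proposition~\ref{avoid}, the family $\F(A,\phi,\pi^{-1}(U)\setminus D)\subset\F_0$ $d$-sweeps.
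\end{proof}

The following proposition turns a failure of density in $K$ into a condition that holds at every point of $K$.

\begin{prop}\label{dodge}
Let $r>j$, and let $O$ be an open $(L_r\times\Gamma'_r)$-invariant subset of $K$ that is not dense. Let $W_a\subset B$ be open sets such that $L_r\Gamma_r\bigcup_aW_a$ is dense, and let $n_a$ and $N$ be natural numbers. Then there are an index $a$, a number $l\ge n_a$, an $n_a$-plot $\phi:P\to L_l$, and a nonempty open set $U$ with $\phi U\subset W_a$ that have the following property.

\smallskip\noindent
$(*)$ For every $x\in K$, every $l$-plot $\psi:T\to L$ with $\psi\pi(x)\subset U$, and every nonzero $\tau\in H^e(T)$ with $e\le N$, the class $\tau$ is nonzero on
$$\{(p,t)\in P\times T\mid(\phi(p)+\psi(t))x\notin O\}.$$
\end{prop}
\begin{proof}
Take a simple set $S$ that meets $K$ and misses $O$. Let $L_kS$ be $(k,d)$-abundant over $V$, and write $L_k=\{f_1,\dots,f_n\}$. After shrinking $V$ we find elements $g_i\in L_r\times\Gamma_r$ and indices $a_i$ with $g_if_iV\subset W_{a_i}$ for $i=1,\dots,n$. Put
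$$k'=\max\{k,n_{a_1},\dots,n_{a_n}\},\qquad d_i=d+(n-i)N,$$
$$S_i=\{z\in Z\mid f_ez\in S\text{ for some }e\le i\}.$$
Assume that the proposition is false. We prove by induction on $i$ that there are a $k'$-plot $\phi$ and a point $b$ with $\phi b\subset V$ such that $\F(S_i,\phi,Z_b)$ does not $d_i$-sweep. Since $S_n=L_kS$, the case $i=n$ is a contradiction. Since $S_0=\emptyset$, for $i=0$ we can take the zero plot and any $b\in V$.

Let $\phi:P\to L_l$, $l\ge k'$, be the plot for $i-1$. By local constancy there is a nonempty open set $U$ with $\phi U\subset V$ such that
\begin{equation}\label{notsweep}
\F(S_{i-1},\phi,\pi^{-1}(U))\ \text{ does not $d_{i-1}$-sweep.}
\end{equation}
By assumption, $(*)$ fails for $a_i$, $l$, $\phi$ and the open set $g_if_iU$. We write the point of $K$ at which it fails as $g_if_ix$ and use that $O$ is $g_i$-invariant. This gives an $l$-plot $\psi:T\to L$ with $\psi\pi(x)\subset U$ and a nonzero class $\tau$ on $T$, of degree at most $N$, that vanishes on the complement of
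$$E=\{(p,t)\in P\times T\mid (f_i+\phi(p)+\psi(t))x\in O\}.$$
Let $U'$ be an open neighborhood of $\pi(x)$ with $\psi U'\subset U$. Put
$$F=\{f_i+\phi(p)+\psi(t)\mid(p,t)\in E\},\qquad D=\{z\in Z\mid Fz\cap S\ne\emptyset\}.$$
The set $F$ is finite and $Fx\subset O$. Since $O$ misses $\Sym S$, the neighborhood $\{x'\in K\mid Fx'\subset O\}$ of $x$ misses $\Sym D$. By Proposition~\ref{dense}, $D$ is not abundant over $U'$.

Apply Proposition~\ref{avoid} to $D$, $U'$, the $k'$-plot $\phi+\psi$, and $d_i$. We get a $k'$-plot $\phi'$ and a point $b'$ with $\phi'b'\subset V$. We claim that they complete the inductive step. Otherwise there are points $z_{t'}\in\pi^{-1}(U')\setminus D$, $t'\in T'$, and a nonzero class $\tau'$ on $T'$, of degree at most $d_i$, that vanishes on
$$\{(p,t,t')\mid(\phi(p)+\psi(t))z_{t'}\notin S_i\}.$$
Suppose that $(p,t)\in E$ and that the point $(\phi(p)+\psi(t))z_{t'}$ lies in $S_i$. Then it lies in $S_{i-1}$, because $z_{t'}\notin D$. So, by Proposition~\ref{cup}, the class $\tau\tau'$ vanishes on
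$$\{(p,t,t')\mid(\phi(p)+\psi(t))z_{t'}\notin S_{i-1}\}.$$
Thus the points $\psi(t)z_{t'}\in\pi^{-1}(U)$, $(t,t')\in T\times T'$, form a sweepout of degree at most $N+d_i=d_{i-1}$. This contradicts \eqref{notsweep}.
\end{proof}

\begin{thm}\label{extension}
The flow $K$ is flexible, and $\pi:K\to B$ is dominant.
\end{thm}
\begin{proof}
By Proposition~\ref{kernel} only flexibility remains to be proved. Suppose that it fails for a number $l$ and a nonempty set $G\cap K$, where $G$ is simple. Let $L_kG$ be $(k,d)$-abundant over $V$. Put
$$N=(d+1)|L_k|,\qquad U_0=V,\qquad l_0=\max\{k,l,j+1\}.$$

For $i=1,\dots,N$ we make the following choices. Since $B$ is flexible, there is $r_i\ge l_{i-1}$ such that $L_{r_i}\Gamma_{r_i}O_{m,l_{i-1}}(U_{i-1})$ is dense in $B$ for all $m\ge r_i$. By our assumption there is $m_i\ge r_i$ such that
$$O_i=L_{r_i}\Gamma'_{r_i}O_{m_i,l}(G\cap K)$$
is not dense in $K$. For each $(m_i,l_{i-1})$-crossing $F$ put $W_F=\{b\mid Fb\subset U_{i-1}\}$, and choose $n_F$ with $F\subset L_{n_F}$. Proposition~\ref{dodge} provides a crossing $F$, a number $l_i$, a plot $\phi_i:P_i\to L_{l_i}$ and an open set $U_i$ that satisfy $(*)$ for $O_i$. Let $\lambda_i:S^1\to L$ be a plot with the image $F$. Then $(\lambda_i+\phi_i)U_i\subset U_{i-1}$.

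The plots $\lambda_1,\phi_1,\dots,\lambda_N,\phi_N$ are supported in successive disjoint intervals of coordinates. So their sum is an $l_0$-plot
$$\Phi:\prod_{i=1}^N(S^1\times P_i)\to L,\qquad \Phi U_N\subset V.$$
By Proposition~\ref{copies} there is $x\in K\cap\pi^{-1}(U_N)$ such that $\F(L_kG,\Phi,\Sym x)$ $d$-sweeps.

Let $\theta_i$ be the generator of $H^1$ of the $i$-th circle. By descending induction we define sets $T_i\subset\prod_{e>i}(S^1\times P_e)$ on which $\theta_{i+1}\cdots\theta_N\neq0$. We start with the point $T_N$. Given $T_i$, let $\psi_i$ be the restriction of $\sum_{e>i}(\lambda_e+\phi_e)$ to $T_i$. It is an $l_i$-plot with $\psi_i\pi(x)\subset U_i$. By $(*)$, the class $\theta_{i+1}\cdots\theta_N$ is nonzero on
$$D_i=\{(p,t)\in P_i\times T_i\mid(\phi_i(p)+\psi_i(t))x\notin O_i\}.$$
We put $T_{i-1}=S^1\times D_i$. In the end, $\theta_1\cdots\theta_N\ne0$ on $T_0$.

We claim that for all $h\in L_k$ and $g\in\Sym$, each $\theta_i$ vanishes on
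$$M=\{u\in T_0\mid (h+\Phi(u))gx\in G\}.$$
Otherwise some component $M_0$ of $M$ projects onto the $i$-th circle. Choose $u\in M_0$ at which the summand $\lambda_i$ equals $0$. The summand $\lambda_i$ is the only one that involves the coordinate $m_i$. Hence $\Phi(M_0)-\Phi(u)$ is an $(m_i,l)$-crossing, and
$$(h+\Phi(u))gx\in O_{m_i,l}(G\cap K).$$
We have $h+\Phi(u)=h'+\phi_i(p)+\psi_i(t)$ with $h'\in L_{r_i}$ and $(p,t)\in D_i$. Since $g\in\Gamma'_{r_i}$, it follows that $(\phi_i(p)+\psi_i(t))x\in O_i$. This contradicts the definition of $D_i$ and proves the claim.

Every member of $\F(L_kG,\Phi,\Sym x)$ meets $T_0$ in a union of $|L_k|$ such sets $M$. So any product of $|L_k|$ of the classes $\theta_i$ vanishes on this intersection. Proposition~\ref{nil} gives $\theta_1\cdots\theta_N=0$ on $T_0$, a contradiction.
\end{proof}

\section{Invariant filters}

\begin{definition}
A \emph{system} is a flexible flow $B$ with the following data.
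\begin{enumerate}
\item A continuous map $\sigma:B\to\Sigma$ with $\sigma(h\gamma b)=\sigma(b)+h$ for $h\in L$, $\gamma\in\Gamma$.
\item For every $j\in\N$, proper filters $\U_j(b)$ on $\N$ that contain the cofinite sets and are generated by the values at $b$ of countably many Borel maps $B\to2^\N$. We require that $\U_j(h\gamma b)=\U_j(b)$ for $h\in L$, $\gamma\in\Gamma_j$.
\end{enumerate}
An \emph{extension} of $B$ is a system $B'$, whose groups have the form $\Gamma'=\Gamma\times\Theta$ and $\Gamma'_r=\Gamma_r\times\Theta_r$, together with a dominant map $\pi:B'\to B$. This map must be $(L\times\Gamma)$-equivariant and $\Theta$-invariant, and must satisfy $\sigma'=\sigma\pi$ and $\U'_j(x)\supset\U_j(\pi(x))$.
\end{definition}

The space $\Sigma$ with the identity map and the cofinite filters is a system. We identify subsets of a system with their preimages in its extensions.

\begin{prop}\label{limit}
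The inverse limit of a countable well-ordered tower of extensions is an extension of each of its terms.
\end{prop}
\begin{proof}
We may assume that the tower is a sequence $(B_n)$. We take the unions of the groups and the unions of the filters. The bonding maps have dense images, and they are uniformly continuous for suitable complete metrics. By the Mittag-Leffler theorem~\cite[II.3.5]{Bo}, the projections from the limit have dense images. The open subsets of the spaces $B_n$ form a base of the limit. It follows that the projections are dominant. Finally, a number $r$ that verifies flexibility for an open set $G\subset B_n$ also verifies it for the preimage of $G$.
\end{proof}

\begin{prop}\label{onelimit}
Let $A_0,A_1,\dots$ be $\Gamma_j$-invariant Borel subsets of a system. Then in some extension there is a $\Gamma'_j$-invariant Borel set, denoted by $\lim_nA_n$, such that for every point $x$
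$$\{n\mid x\in A_n\Leftrightarrow x\in\textstyle\lim_nA_n\}\in\U'_j(x).$$
\end{prop}
\begin{proof}
Define $\xi_n(b)\in2^L$ by setting $\xi_n(b)(h)=1$ if and only if $hb\in A_n$. Let
$$\Lambda(b)=\bigcap_{I\in\U_j(b)}\overline{\{\xi_n(b)\mid n\in I\}}.$$
This is a nonempty compact set, and $\Lambda(\gamma b)=\Lambda(b)$ for $\gamma\in\Gamma_j$. It meets a clopen set $W$ exactly when $\{n\mid\xi_n(b)\in W\}$ meets all members of $\U_j(b)$. So it is a Borel function of $b$.

Let $L\times\Gamma$ act on $C=(2^L)^\Gamma$ by $(h'\gamma'\eta)_\gamma(h)=\eta_{\gamma\gamma'}(h+h')$. Put
$$Y_b=\{\eta\in C\mid \eta_\gamma\in\Lambda(\gamma b)\text{ and }\eta_{\delta\gamma}=\eta_\gamma\text{ for all }\gamma\in\Gamma,\ \delta\in\Gamma_j\}.$$
The map $b\mapsto Y_b$ is Borel and equivariant, and its values are nonempty and compact. It becomes continuous after we replace $B$ by an invariant dense $G_\delta$ subset. Let $K$ be the flow given by Theorem~\ref{extension}.

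For $x=(b,y_0,y_1,\dots)\in K$, let $\xi(x)\in\Lambda(b)$ be the coordinate of $y_0$ at the unit of $\Gamma$. Let $\U'_j(x)$ be generated by $\U_j(b)$ and the sets
$$\{n\mid\xi_n(b)(h)=\xi(x)(h)\},\qquad h\in L.$$
This filter is proper because $\xi(x)\in\Lambda(b)$. The new generators are permuted by $L$ and are fixed by $\Gamma'_j=\Gamma_j$. For $i\ne j$ we put $\U'_i(x)=\U_i(b)$. Then $K$ is an extension, and we take $\lim_nA_n=\{x\mid\xi(x)(0)=1\}$.
\end{proof}

Let $s$ be a finite sequence of natural numbers, of length $|s|$. Concatenation is written as juxtaposition. A \emph{$b$-tree with the stem $s$} is a set $S\ni s$ of finite sequences extending $s$, closed under taking initial segments of length at least $|s|$, such that
$$\{n\mid tn\in S\}\in\U_{|t|}(b)\qquad\text{for all }t\in S.$$
Such a tree has infinite branches. A finite intersection of $b$-trees with the same stem is a $b$-tree.

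We say that a system \emph{decides} a set $A\subset\Sigma\times\N^\N$ if there are $\Gamma_{|s|}$-invariant Borel sets $A_s\subset B$ with the following property. For comeager many $b$ and every $s$, there is a $b$-tree with the stem $s$ all of whose branches $y$ satisfy
$$(\sigma(b),y)\in A\ \Longleftrightarrow\ b\in A_s.$$
This property passes to extensions. The next theorem is an equivariant parametrized form of the ultrafilter version of the Galvin--Prikry theorem due to Louveau~\cite{Lo}. The argument for stabilization in its proof is the usual proof of the countable chain condition for finite support iterations~\cite{ST}.

\begin{thm}\label{decide}
For every countable family of Borel subsets of $\Sigma\times\N^\N$, every system has an extension that decides all of them.
\end{thm}
\begin{proof}
By Proposition~\ref{limit} it suffices to treat one set. Consider the class of sets $A$ such that every system has an extension deciding $A$. It contains $D\times\N^\N$ for Borel $D$, with $A_s=\sigma^{-1}(D)$. It contains the set $\{y_i=n\}$, with $A_s=B$ if $|s|>i$ and $s_i=n$, and $A_s=\emptyset$ otherwise. It is closed under complements. It remains to show that it contains the union $A$ of any sequence $A^0,A^1,\dots$ of its members.

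Take an extension $B_0$ that decides all $A^i$, and put $D^0_s=\bigcup_iA^i_s$. We construct a tower $B_\alpha$, $\alpha<\omega_1$, with $\Gamma_{|s|}$-invariant Borel sets $D^\alpha_s\subset B_\alpha$. At a successor step we apply Proposition~\ref{onelimit} with $j=|s|$ for each $s$ in turn, and put
$$D_s^{\alpha+1}=D^\alpha_s\cup\textstyle\lim_nD^\alpha_{sn}.$$
At a limit step we take the inverse limit of the spaces and the unions of the sets.

We claim that there is $\alpha$ such that $D^{\alpha+1}_s\setminus D^\alpha_s$ is meager for all $s$. Otherwise, for one $s$ and uncountably many $\alpha$, this difference is comeager in a nonempty open set $W_\alpha\subset B_{\alpha+1}$. The sets $W_\alpha$ are pairwise disjoint. Fix a countable base in each $B_\beta$. There is a countable limit ordinal $\delta$ with the following property: if a basic set of $B_\beta$, $\beta<\delta$, meets some $W_\alpha$, then it meets one with $\alpha<\delta$. Take a set $W_\alpha$ with $\alpha\ge\delta$. Its image in $B_\delta$ is dense in a nonempty basic set $U$ of some $B_\beta$, $\beta<\delta$. Then $U$ meets $W_{\alpha'}$ for some $\alpha'<\delta$, and hence $W_\alpha$ meets $W_{\alpha'}$. This contradiction proves the claim.

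Fix such an $\alpha$. We show that $B_{\alpha+1}$ decides $A$ with $A_s=D^\alpha_s$. Let $b\in B_{\alpha+1}$ lie outside the meager sets $D^{\alpha+1}_s\setminus D^\alpha_s$ and outside the exceptional sets for all $A^i$.

Suppose that $b\in A_s$. Induction on the least $\beta$ with $b\in D^\beta_s$ gives a $b$-tree with the stem $s$ whose branches satisfy $(\sigma(b),y)\in A$.

Suppose that $b\notin A_s$. Note that $b\notin A_t$ implies $\{n\mid b\notin A_{tn}\}\in\U_{|t|}(b)$. Hence there is a $b$-tree $S$ with the stem $s$ such that $b\notin A_t$ for all $t\in S$. If $t\in S$ has length $|s|+i$, then $b\notin A^i_t$. So there is a $b$-tree $S_t$ with the stem $t$ whose branches satisfy $(\sigma(b),y)\notin A^i$. Keep those nodes of $S$ that belong to $S_t$ for each of their initial segments $t\in S$. They form a $b$-tree, since only finitely many conditions are imposed at each node. Its branches satisfy $(\sigma(b),y)\notin A$.
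\end{proof}

\section{A graph of index two}

Let $X$ be the set of pairs $(\sigma,y)$, where $\sigma\in\Sigma$ and $y=(y_0<y_1<\cdots)\in\N^\N$. We allow three kinds of moves from $(\sigma,y)$ to $(\sigma',y')$.
\begin{enumerate}
\item A \emph{step} has length $1$. Here $y'=y$, and $\sigma'-\sigma$ is an element of $L_{y_0}$ adjacent to $0$.
\item A \emph{jump} has length $1$. Here $\sigma'=\sigma$, and $y,y'$ differ in a single coordinate $j\le\min\{y_0,y_0'\}$. We require that $\sigma_m=0$ if $j=2m$, and that $\sigma_m=4m+4$ if $j=2m+1$.
\item A \emph{reset} of length $r\ge1$ is any move with $\sigma'_i=\sigma_i$ and $y'_i=y_i$ for all $i\ge r$.
\end{enumerate}
Let $\rho(x,x')\in\N\cup\{\infty\}$ be the least total length of a sequence of moves from $x$ to $x'$. Since $y$ is increasing, only finitely many points agree with a given one from a given coordinate on. So $\rho$ is a Borel extended metric with finite balls. Two points are at finite distance exactly when they agree from some coordinate on.

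\begin{prop}\label{two}
For every $r\ge1$ the space $X$ has a Borel $2$-coloring with finite $r$-components.
\end{prop}
\begin{proof}
Give $(\sigma,y)$ the color $1$ if $\sigma_r$ is within $2r+2$ of $0$ in $\Z/(8r+8)$, and the color $2$ otherwise. Moves of total length at most $r$ change $\sigma_r$ by at most $r$. If they start at a point of color $1$, then they do not reach $\sigma_r=4r+4$, so they do not change $y_{2r+1}$. Let $n$ be the common value of $y_{2r+1}$ on an $r$-component of color $1$. Then $r\le n$, and $y_0\le n$ during all these moves. So none of the moves changes a coordinate with index greater than $n$, and the component is finite. For the color $2$ the same argument applies to $y_{2r}$.
\end{proof}

A \emph{cocycle} on $X$ is an integer-valued function $\beta$ of pairs of points at finite distance such that $\beta(x,x')+\beta(x',x'')=\beta(x,x'')$.

\begin{thm}\label{cocycle}
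Let $\beta$ be a Borel cocycle on $X$. Suppose that for every $r$ there is an integer $c_r$ such that $|\beta(x,x')|\le c_r$ whenever $\rho(x,x')\le r$. Then for some $R$ there is an $R$-chain $x_0,x_1,\dots$ with infinitely many distinct points such that the sequence $\beta(x_0,x_i)$ is bounded.
\end{thm}
\begin{proof}
Take the coloring from Proposition~\ref{two} for $r=1$, and a Borel map $e$ that selects a point in each $1$-component. Let $q(x)$ be the pair formed by the color of $x$ and the residue of $\beta(e(x),x)$ modulo $c_1+1$. Then
\begin{equation}\label{flat}
\rho(x,x')\le1,\quad q(x)=q(x')\quad\Longrightarrow\quad\beta(x,x')=0.
\end{equation}
Let $x^{(k)}$ be obtained from $x$ by setting $\sigma_i=0$ and $y_i=i$ for $i<k$. Put $\beta_k(x)=\beta(x^{(k)},x)$. If $x$ and $x'$ agree from the coordinate $k$ on, then $\beta(x,x')=\beta_k(x')-\beta_k(x)$. The functions $q$ and $\beta_k$ are Borel, and each has finitely many values.

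By Theorem~\ref{decide} there is a system $B$ that decides all their level sets. We use only trees that consist of increasing sequences. For comeager many $b$ and every increasing $s$, each of the functions $q(\sigma(b),\cdot)$ and $\beta_k(\sigma(b),\cdot)$ is constant on the branches of some $b$-tree with the stem $s$. By the Baire property there are a value $q_0$ and a nonempty open set $G$ such that, for comeager many $b\in G$, the constant for $q$ and the empty stem equals $q_0$.

Let $r\ge1$ be given by the flexibility of $B$ for $G$ and $l=0$. Fix a point
$$b\in\bigcap_{m\ge r}L_r\Gamma_rO_{m,0}(G)$$
whose orbit avoids the meager exceptional sets above. Put $\sigma=\sigma(b)$ and $o=(0,1,\dots,r-1)$.

\smallskip
\emph{Claim.} For every $j\ge r$ there is a $b$-tree $S_j$ with the stem $o$ that has the following property. If two of its branches $y,y'$ differ only in the coordinate $j$, then the points $x=(\sigma,y)$ and $x'=(\sigma,y')$ satisfy $\beta(x,x')=0$, and they are joined by a $2r$-chain on which $|\beta(x,\cdot)|\le c_r+c_1$.

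\smallskip
Start with a $b$-tree with the stem $o$ on whose branches $\beta_{j+1}(\sigma,\cdot)$ is constant. This gives $\beta(x,x')=0$. If $j<2r$, then a single reset is the required chain.

Let $j\ge2r$ and $m=\lfloor j/2\rfloor$. There are $h_0\in L_r$, $\gamma\in\Gamma_r$ and an $(m,0)$-crossing $F$ with $(F+h_0)\gamma b\subset G$. The filters are $L$-invariant. So there is one $\gamma b$-tree $S$ with the empty stem such that
$$q(\sigma+h_0+h,z)=q_0\qquad\text{for all $h\in F$ and all branches $z$ of $S$.}$$
Choose $s\in S$ of length $r$ with $s_0\ge j$ and $F\subset L_{s_0}$. We have $\U_i(\gamma b)=\U_i(b)$ for $i\ge r$. Hence $\{ot\mid st\in S\}$ is a $b$-tree. Let $S_j$ be its intersection with the tree we started with.

Let $y=ov$ and $y'=ov'$ be as in the Claim. We reset $x$ to $(\sigma+h_0,sv)$. Then we go by steps along $F$ to a point $(\sigma+h_0+h,sv)$ at which a jump in the coordinate $j$ is allowed. Such a point exists because $F$ projects onto the $m$-th summand. We jump to $(\sigma+h_0+h,sv')$, return by steps to $(\sigma+h_0,sv')$, and reset to $x'$. Both resets have length $r$, and by \eqref{flat} the cocycle vanishes on all the steps. This proves the Claim.

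\smallskip
We may assume that $S_r\supset S_{r+1}\supset\cdots$. We choose numbers $a_{k,j}$, $r\le j\le k$, in the lexicographic order of the pairs $(k,j)$, each greater than all the preceding ones. We require that $ta_{k,j}\in S_i$ whenever $r\le i\le k$, the node $t\in S_i$ has length $j$, and its entries after $o$ are among the preceding numbers. This is possible, since there are finitely many conditions and each of them defines a member of $\U_j(b)$. By construction, the sequence
$$o\,(a_{k_r,r},a_{k_{r+1},r+1},\dots)$$
is a branch of $S_k$ whenever $r\le k\le k_r\le k_{r+1}\le\cdots$ and $k_j\ge j$ for all $j$.

Let $y^k$ be this sequence for $k_j=\max\{k,j\}$. We pass from $y^k$ to $y^{k+1}$ by changing the coordinates $k,k-1,\dots,r$ one at a time. All the intermediate sequences are branches of $S_k$. Concatenating the chains from the Claim, we obtain a $2r$-chain through the distinct points $(\sigma,y^k)$, $k\ge r$, on which $|\beta(x_0,\cdot)|\le c_r+c_1$.
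\end{proof}

Now we define the graph. We begin with a variant of the combinatorial horoball of Groves and Manning~\cite{GM}. Join distinct points $(x,n)$ and $(x',n')$ of $X\times\N$ by an edge if
$$|n-n'|\le1\qquad\text{and}\qquad\rho(x,x')\le\min\{n,n'\}.$$
Filling in all triangles, we obtain a locally finite $2$-complex $Q$. The \emph{level} of a simplex is the least second coordinate of its vertices. The edges of a triangle of level $n$ have level $n$, except possibly for one edge of level $n+1$.

Cut every edge of level $n$ into $2^n$ equal parts. Cut every triangle of level $n$ into $4^n$ equal triangles in the standard way, and bisect those of them that have a side on the exceptional edge. This defines a simplicial subdivision $Q'$ of $Q$. Let $\G$ be its $1$-skeleton.

The vertices of $\G$ are finitely supported probability vectors on $X\times\N$, so $\G$ is a locally finite Borel graph. Choose in a Borel way a point $\bar v=(x(v),n(v))$ in the support of each vertex $v$. The map $v\mapsto\bar v$ is finite-to-one. It takes adjacent vertices to equal or adjacent vertices of $Q$. Every edge of $\G$ at $v$ has $\ell^1$-length at most $2^{2-n(v)}$.

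For the upper bound we combine the barycentric coloring with the usual argument for unions in asymptotic dimension theory (see~\cite{BD}).

\begin{prop}\label{upper}
$\asi(\G)\le2$.
\end{prop}
\begin{proof}
Given $r\ge1$, choose $n$ with $r2^{2+r-n}<1/3$. Call a vertex $v$ \emph{high} if $n(v)\ge n$, and \emph{low} otherwise. Two high vertices at distance at most $r$ in $\G$ are at $\ell^1$-distance less than $1/3$.

Let $v_1\ge v_2\ge v_3\ge v_4=0$ be the largest coordinates of a high vertex $v$. Since $\sum_{i=1}^3i(v_i-v_{i+1})=1$, there is $i\in\{1,2,3\}$ with $v_i-v_{i+1}\ge1/6$. We color $v$ by the least such $i$. If two high vertices of color $i$ are at $\ell^1$-distance less than $1/3$, then their $i$ largest coordinates are attained at the same points. So the supports of the vertices in an $r$-component of the set of high vertices have a common point. Such a component is therefore finite, and its image under $v\mapsto\bar v$ has diameter at most $2$ in the $1$-skeleton of $Q$.

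Let $R=(2r+2)(n+2r+2)$. Color $X$ by $1$ and $2$ with finite $R$-components, using Proposition~\ref{two}. Give a low vertex $v$ the color of $x(v)$. Let $v,w$ be successive low vertices of a monochromatic $r$-chain. Then $\bar v$ and $\bar w$ are at distance at most $2r+2$ in the $1$-skeleton of $Q$, so $\rho(x(v),x(w))\le R$. It follows that an $r$-component of our coloring contains finitely many low vertices. Since $\G$ is locally finite, it contains only finitely many $r$-components of the set of high vertices. Hence it is finite.
\end{proof}

\begin{thm}
The locally finite Borel graph $\G$ is hyperfinite, and
$$\asi(\G)=2.$$
\end{thm}
\begin{proof}
Call $v$ and $w$ $k$-equivalent if $v=w$, or if $n(v),n(w)\le k$ and $x(v),x(w)$ agree from the coordinate $k$ on. These finite Borel equivalence relations increase to the connectedness relation of $\G$. So $\G$ is hyperfinite.

The components of $Q$ are simply connected. Indeed, every neighbor of $(x,n)$ of level at least $n$ is equal or adjacent to $(x,n+1)$. So a lowest vertex of an edge loop can be raised by a homotopy. After finitely many such homotopies all vertices of the loop lie on one level and are pairwise equal or adjacent. Then the loop is null-homotopic.

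The components of $\G$ have one end. Indeed, given a finite set of vertices, all but finitely many vertices $v$ can be joined to $\bar v$ inside a simplex, and then to infinity along the ray $\{x(v)\}\times[n(v),\infty)$, without meeting this set. Two such rays in the same component are joined by edges of $Q$ at all sufficiently high levels, unless they overlap.

By Proposition~\ref{upper} it remains to show that $\G$ has no Borel $2$-coloring with finite $1$-components. Suppose that it has one. Contracting the $1$-components to points, we obtain a locally finite Borel graph $\mathcal T$, in which two components are joined by a single edge if they contain adjacent vertices. Every triangle of $Q'$ has two vertices of the same color, so the contraction extends to a simplicial map $Q'\to\mathcal T$. Every edge loop in $\mathcal T$ is the image of a loop in $Q'$. Hence the components of $\mathcal T$ are trees. They have one end, because the contracted sets are finite and connected.

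Orient each edge of $\mathcal T$ toward the end. Then each vertex has exactly one outgoing edge, and the part of the tree behind any edge is finite. For $x,x'\in X$ at finite distance, consider the path in $\mathcal T$ from the image of $(x,0)$ to the image of $(x',0)$. Let $\beta(x,x')$ be the number of its forward edges minus the number of its backward edges. This is a Borel cocycle. If $\rho(x,x')\le r$, then $(x,0)$ and $(x',0)$ are joined in $\G$, through the level $r$, by a path of length at most $3\cdot2^r$. So the path in $\mathcal T$ has length at most $3\cdot2^r$, and Theorem~\ref{cocycle} applies to $\beta$.

The resulting chain gives an edge path in $\mathcal T$ that visits infinitely many vertices, and whose height relative to its initial vertex is bounded by some integer $M$. This path never traverses the $(M+1)$-st edge of the oriented ray from its initial vertex. Therefore it stays in the finite part of the tree behind that edge. This contradiction completes the proof.
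\end{proof}

\end{document}
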